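\documentclass[12pt, a4paper]{article}
\usepackage{amsthm,amsmath,amssymb,enumitem}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\Large\bfseries A Bernstein-von Mises theorem and efficient estimation for hyperbolic dynamical systems observed in noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider inference for the parameter of a deterministic chaotic system from $n$ noisy observations of one orbit, whose initial state is unknown.
For uniformly hyperbolic systems, maximum likelihood and Bayes procedures are known to be consistent, but their rates and limit distributions have remained open.
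We show that, if the true map has a mixing hyperbolic attractor, then the model is locally asymptotically normal at rate $n^{-1/2}$, and we characterise when the information is non-singular.
When it is, and the parameter is identifiable, the marginal posterior satisfies a Bernstein-von Mises theorem for almost every initial state in the basin of the attractor, and the posterior mean is efficient.
The noise need not be small, the state may be partially observed, and the other maps in the model need not be hyperbolic.
If they are, the maximum likelihood estimator is efficient as well.
The proof moves the initial state along the conjugacy between the maps, which removes the exponential growth of the derivatives of the likelihood and turns the prior on the initial state into a smooth family of Gibbs measures.
\end{abstract}

\textbf{Keywords:}
Bernstein-von Mises theorem, chaos, Gibbs measure, hyperbolic attractor, local asymptotic normality, maximum likelihood, observational noise, structural stability.

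\medskip

\textbf{Subject Classifications:} Primary 62F12; secondary 62F15, 37D20.

\section{Introduction}\label{sec:intro}

Deterministic models with sensitive dependence on initial conditions are fitted to noisy measurements in meteorology, population biology and celestial mechanics; cf.~\cite{MMP} for a review of the statistical theory and its open questions.
A state evolves under a map $T_\theta$ with an unknown parameter $\theta\in\R^d$, and one observes $Y^{(n)}=(Y_0,\dots,Y_{n-1})$, where
\begin{equation}\label{eq:model}
x_{k+1}=T_\theta(x_k),\qquad Y_k\sim q_\theta(\cdot\mid x_k),
\end{equation}
and the observations are independent given the orbit.
The initial state $x_0$ is a nuisance parameter.
Integrating it out with respect to a prior $m_\theta$ gives the likelihood
\begin{equation}\label{eq:lik}
L_n(\theta)=\int\prod_{k=0}^{n-1}q_\theta\big(Y_k\mid T_\theta^kx\big)\,dm_\theta(x),
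\end{equation}
which can be maximised or combined with a prior on $\theta$.

Likelihood methods for~\eqref{eq:model} go back at least to Berliner~\cite{Berliner}, who pointed out how irregular the likelihood of a chaotic system is.
The derivatives of $T_\theta^kx$ in $\theta$ and $x$ grow exponentially in $k$, so a Taylor expansion of the integrand in~\eqref{eq:lik} is of no use at the scale $n^{-1/2}$.
Nor can one first recover the orbit and then proceed as if it were known, since under Gaussian noise the states of a chaotic system cannot in general be estimated consistently~\cite{Lalley}; cf.~also~\cite{Judd}.
For particular maps, estimating equations give asymptotically normal estimators that avoid the likelihood~\cite{Lele}.

The general results that we know of concern consistency.
McGoff, Mukherjee, Nobel and Pillai~\cite{MMNP} prove that the maximiser of~\eqref{eq:lik}, with an invariant measure $m_\theta$, is consistent for a class of systems that includes uniformly hyperbolic (Axiom~A) diffeomorphisms.
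Posterior consistency for hidden Gibbs processes is proved in~\cite{MMN}; cf.~\cite{LLV} for related results.
For hidden Markov models the next steps, asymptotic normality of the maximum likelihood estimator and the Bernstein-von Mises theorem, were taken in~\cite{BRR,DMR,dGS}.
Those proofs need the hidden chain to forget its state, which a deterministic system never does.
To our knowledge, the rate, the limit distribution and the efficiency of likelihood methods in~\eqref{eq:model} have remained open, even for smooth perturbations of a linear map of the torus observed in Gaussian noise.

We settle these questions for smooth families of maps when the true map $T_{\theta_0}$ has a mixing hyperbolic attractor.
First, the model is locally asymptotically normal (LAN) at rate $n^{-1/2}$ (Theorem~\ref{theo:LAN}).
The prior $m_\theta$ may be the natural invariant measure of the attractor, or have any continuous density with compact support in its basin, and the information matrix $\cI$ is the same for all these choices.
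Second, if $\theta_0$ is identifiable and $\cI$ is non-singular, then the posterior mean $\bar\theta_n$ is efficient and
\begin{equation}\label{eq:BvM}
\sup_B\Big|\Pi\big(\sqrt n(\theta-\bar\theta_n)\in B\mid Y^{(n)}\big)-N(0,\cI^{-1})(B)\Big|\to0
\end{equation}
almost surely, for almost every initial state in the basin (Theorem~\ref{theo:BvM}).
Here hyperbolicity is assumed at $\theta_0$ only.
Third, if it holds throughout the parameter set, then the maximiser of~\eqref{eq:lik} is asymptotically normal and efficient (Theorem~\ref{theo:MLE}).
For additive noise, identifiability and non-singularity reduce to elementary conditions on the equation of motion (Proposition~\ref{prop:additive}).

The idea of the proof comes from Serra~\cite{Serra}, who studies the frequency of a periodic signal of unknown shape.
There the least favourable direction for the shape is tangent to the time shifts.
Instead of perturbing the shape linearly in this direction, Serra applies an exact time shift that depends on the frequency, and uses that a stationary prior is unaffected by it.
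In model~\eqref{eq:model} the least favourable direction for the initial state is tangent to the conjugacy $h_\theta$ between $T_{\theta_0}$ and $T_\theta$.
A linear perturbation leaves a second-order error, which the dynamics amplifies exponentially, whereas the orbit of $h_\theta(x)$ stays within $O(|\theta-\theta_0|)$ of that of $x$ for all time.
We therefore reparametrise the initial state by $h_\theta$.
In contrast with~\cite{Serra}, this changes the prior, but only within the class of Gibbs measures, and the potential is smooth in $\theta$.
Conjugacies and symbolic coding are used in~\cite{MMNP} to prove consistency, and in~\cite{Ruelle97} to differentiate invariant measures.

After the reparametrisation, the conditional law of the orbit given the data is a one-dimensional Gibbs measure with unbounded random interactions.
We show that it forgets its boundary conditions by a coupling argument in the spirit of~\cite{BFG}; related stability results for the filter of a known expanding or hyperbolic map are in~\cite{BDM,OKB}.
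An interpolation inequality transfers the forgetting to the derivatives in $\theta$.
The log-likelihood is then close to a sum of stationary terms, and we can follow the scheme of~\cite{BRR,DMR}.

Section~\ref{sec:prelim} collects the facts from hyperbolic dynamics that we use, and Section~\ref{sec:problem} describes the model.
The results are in Sections~\ref{sec:expansion} and~\ref{sec:posterior}, examples in Section~\ref{sec:examples}, and limitations in Section~\ref{sec:discussion}.
Appendices~\ref{app:expansion} to~\ref{app:examples} contain the proofs.

\section{Preliminaries}\label{sec:prelim}

We write $\N=\{1,2,\dots\}$, $\nabla$ for the gradient in $\theta$, and $\partial_v=v^T\nabla$.
The letters $C$ and $c$ denote positive non-random constants that may change from line to line.
On a closed ball $V\subset\R^d$ we use the Landau-Kolmogorov interpolation inequality
\begin{equation}\label{eq:interp}
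\|g\|_{C^2(V)}\le C\|g\|_{C^0(V)}^{1/3}\|g\|_{C^3(V)}^{2/3}.
\end{equation}

A \emph{subshift of finite type} is the set $\Sigma$ of sequences $\omega\in\{1,\dots,K\}^\Z$ in which every pair $(\omega_j,\omega_{j+1})$ belongs to a given set of allowed pairs.
The left shift is denoted by $\sigma$.
The subshift is \emph{mixing} if there is an $r\in\N$ such that any two symbols can be joined by an allowed word with any prescribed number $r'\ge r$ of symbols between them.
For $\lambda\in(0,1)$ and a function $g$ on $\Sigma$, the H\"older norm $\|g\|_\lambda$ is the smallest $b$ such that $|g|\le b$ and, for all $m\ge0$,
\[
|g(\omega)-g(\omega')|\le b\lambda^m\quad\text{whenever }\omega_j=\omega_j'\text{ for }|j|<m.
\]
Let $\|\varphi\|_\lambda<\infty$.
For a finite interval $I\subset\Z$ and $\omega\in\Sigma$, let $\gamma_I^\omega$ be the probability measure on the sequences $\omega'\in\Sigma$ that agree with $\omega$ outside $I$, with weights
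\begin{equation}\label{eq:spec}
\gamma_I^\omega(\omega')\propto\exp\sum_{k\in\Z}\big\{\varphi(\sigma^k\omega')-\varphi(\sigma^k\omega)\big\}.
\end{equation}
Fix $\eta\in\Sigma$.
For $J=\Z$ or $J=\N$, let $\Omega_J=\{\omega\in\Sigma:\omega_j=\eta_j\text{ for }j\notin J\}$, so that $\Omega_\Z=\Sigma$.
A probability measure on $\Omega_J$ is a \emph{Gibbs measure} for $\varphi$ if, for every finite interval $I\subset J$, its conditional law given the coordinates outside $I$ is $\gamma_I^\omega$.

Let $M$ be a compact Riemannian manifold without boundary, isometrically embedded in a Euclidean space, with volume measure $dx$.
Let $T$ be a diffeomorphism of $M$, and $U$ an open set with $T(\overline U)\subset U$.
The set $\Lambda=\bigcap_{k\ge0}T^kU$ is a \emph{mixing hyperbolic attractor} if $T$ is topologically mixing on $\Lambda$ and the tangent bundle over $\Lambda$ has a continuous invariant splitting $E^s\oplus E^u$, with $E^u\neq\{0\}$, such that $\|DT^k|_{E^s}\|$ and $\|DT^{-k}|_{E^u}\|$ decay exponentially in $k$, uniformly on $\Lambda$.
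Its \emph{basin} is the open set $\bigcup_{k\ge0}T^{-k}U$.
The case $\Lambda=M$ is that of a mixing Anosov diffeomorphism.

Let now $T_\theta$ be diffeomorphisms such that $(\theta,x)\mapsto T_\theta(x)$ is $C^\infty$, and let $T_{\theta_1}$ have a mixing hyperbolic attractor $\Lambda$.
The following classical facts hold for $\theta$ in a small closed ball $V$ around $\theta_1$, and for $\lambda$ close enough to 1.

\begin{enumerate}[label=(H\arabic*)]
\item \emph{Smooth structural stability}~\cite{KKPW,Contreras,Ruelle97}.
The set $\Lambda_\theta=\bigcap_kT_\theta^kU$ is a mixing hyperbolic attractor, and there are homeomorphisms $h_\theta:\Lambda\to\Lambda_\theta$ with $T_\theta h_\theta=h_\theta T_{\theta_1}$ and $h_{\theta_1}$ the identity.
A Markov partition of small diameter~\cite[Chapter~3]{Bowen} gives a mixing subshift $\Sigma$ and a continuous surjection $\pi:\Sigma\to\Lambda$ with $T_{\theta_1}\pi=\pi\sigma$.
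Put
\[
\pi_\theta=h_\theta\pi,\qquad\varphi_\theta=-\log\big|\det DT_\theta|_{E_\theta^u}\big|\circ\pi_\theta,
\]
so that $T_\theta\pi_\theta=\pi_\theta\sigma$.
The maps $\theta\mapsto\pi_\theta$ and $\theta\mapsto\varphi_\theta$ are $C^3$ for the norm $\|\cdot\|_\lambda$.

\item \emph{Equilibrium states}~\cite{Bowen,Ruelle78,Young}.
The potential $\varphi_\theta$ has a unique Gibbs measure $\nu_\theta^\Z$ on $\Sigma$.
It is shift invariant and mixing, has full support, and is a $C^1$ function of $\theta$ in the norm dual to $\|\cdot\|_\lambda$.
For continuous $g$ and $\epsilon>0$, the $\nu_\theta^\Z$-probability that $n^{-1}\sum_{k<n}g\circ\sigma^k$ differs from its mean by more than $\epsilon$ decays exponentially in $n$.
The image $\mu_\theta$ of $\nu_\theta^\Z$ under $\pi_\theta$ is the Sinai-Ruelle-Bowen (SRB) measure of $\Lambda_\theta$.

\item \emph{Invariant manifolds}~\cite{HP,Bowen,Ruelle76}.
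Every point of the basin is on the stable manifold of a point of $\Lambda_\theta$, and each such manifold meets $\Lambda_\theta$ in a dense subset.
The local stable manifold of $h_\theta z$ depends continuously on $(\theta,z)$ in the $C^1$ topology, and $T_\theta^k$ contracts it by a factor $C\lambda^k$.
The set $\pi_\theta(\Omega_\N)$, an unstable fibre of a rectangle of the partition, is a compact subset with non-empty interior of an unstable manifold.
Almost every point of it, for the volume of that manifold, has exactly one preimage in $\Omega_\N$.

\item \emph{Absolute continuity}~\cite[Chapter~8]{BP}.
Let $D$ and $D'$ be smooth discs of dimension $\dim E^u$, transversal to the stable manifolds.
A \emph{holonomy} is a continuous injection $z\mapsto z'$ from $D$ to $D'$ such that, for some $N$, the points $T_\theta^Nz$ and $T_\theta^Nz'$ always lie on a common local stable manifold.
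A holonomy is absolutely continuous, with Jacobian
\[
\lim_{k\to\infty}\frac{|\det DT_\theta^k|_{T_zD}|}{|\det DT_\theta^k|_{T_{z'}D'}|}.
\]
The convergence is uniform in $\theta$, $z$ and the discs, as long as $N$ is fixed and the transversality is uniform.
\end{enumerate}

\section{Statement of the problem}\label{sec:problem}

\subsection{Model and priors}

The parameter set $\Theta\subset\R^d$ is compact, and the true parameter $\theta_0$ is an interior point.
The diffeomorphisms $T_\theta$ of $M$ are defined, and jointly $C^\infty$, for $\theta$ in an open set $\mathcal O\supset\Theta$.
The observations take values in a measurable space $\mathcal Y$, and $q_\theta(\cdot\mid x)$ is a jointly measurable, positive density with respect to a $\sigma$-finite measure $dy$.
We assume throughout that $(\theta,x)\mapsto\log q_\theta(y\mid x)$ has $C^4$ norm at most $G(y)<\infty$ on $\mathcal O\times M$, where
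\begin{equation}\label{eq:moments}
\sup_{\theta,x}\int G(y)^sq_\theta(y\mid x)\,dy<\infty\quad\text{for every }s\ge1.
\end{equation}
This covers a smooth function of the state observed in Gaussian or Student noise of any size, and Poisson counts with a smooth positive intensity.

The prior is $\Pi(d\theta)\,m_\theta(dx)$, where $m_\theta$ is a Markov kernel and $\Pi$ has a Lebesgue density $\varpi$ on $\Theta$, continuous and positive at $\theta_0$.
The marginal posterior for $\theta$ has density proportional to $\varpi L_n$.
We call $\theta_1\in\Theta$ \emph{regular} if $T_{\theta_1}$ has a mixing hyperbolic attractor $\Lambda$ and one of the following holds for all $\theta$ near $\theta_1$.
\begin{enumerate}[label=\alph*)]
\item $m_\theta(dx)=\rho(x)\,dx$, for a continuous density $\rho$ with compact support in the basin of $\Lambda$.
\item $m_\theta=\mu_\theta$, the SRB measure of $\Lambda_\theta$.
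\end{enumerate}
Case a) does not require the attractor to be computed, and for an Anosov map it allows every continuous density on $M$.
Case b) gives a stationary likelihood, as in~\cite{MMNP}.
\emph{We assume throughout that $\theta_0$ is regular.}

We write $P_{\theta,x}$ for the law of $(Y_k)_{k\ge0}$ given $x_0=x$.
For $\theta$ near a regular point, $P_\theta=\int P_{\theta,x}\,d\mu_\theta(x)$ is a stationary law, which we extend to $(Y_k)_{k\in\Z}$, with expectation $E_\theta$.
We denote by $p_n(\theta)$ the density of $Y^{(n)}$ under $P_\theta$, so that $L_n=p_n$ in case b).

The data have law $P=\int P_{\theta_0,x}\,dm^*(x)$.
Here $m^*$ is any probability measure that is absolutely continuous with respect to the sum of $\mu_{\theta_0}$ and the volume on the basin of $\Lambda_{\theta_0}$.
It need not be related to the prior.
Since $m^*$ is arbitrary, a statement that holds $P$-almost surely holds $P_{\theta_0,x}$-almost surely for Lebesgue almost every $x$ in the basin.

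\subsection{The least favourable direction}\label{sec:lfd}

The following computation motivates our parametrisation, and is not used in the proofs.
It is closely related to least squares shadowing~\cite{Wang}.
Let $Y_k$ be $x_k$ plus a standard normal vector, let $T=T_{\theta_0}$ and $x\in\Lambda_{\theta_0}$, and put $\dot h=\partial_vh_\theta$ at $\theta_0$.
Differentiating $T_\theta^kh_\theta=h_\theta T^k$ gives
\[
\partial_vT_\theta^k(x)=\dot h(T^kx)-DT^k\dot h(x).
\]
If $x$ is known, the Fisher information in the direction $v$ is $\sum_{k<n}|\partial_vT_\theta^k(x)|^2$, which grows exponentially unless $\dot h(x)\in E^s$.
If $x$ is unknown, the efficient information is
\[
\min_{u\in T_xM}\sum_{k<n}\big|\dot h(T^kx)+DT^ku\big|^2=\sum_{k<n}|\dot h(T^kx)|^2+O(1).
\]
Indeed, with $z^2=\sum_{k<n}|DT^ku|^2$, hyperbolicity gives $\sum_{k<n}|DT^ku|\le C(|u|+|DT^{n-1}u|)\le Cz$, so the terms that involve $u$ add up to at least $z^2-Cz\ge-C$.
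Moving the initial state along $h_\theta$ thus reduces the information from exponential to at most linear order, and no other direction does appreciably better.
This argument is local in $x$, and it does not describe the posterior, which is spread over many distinct orbits.

\section{Expansion of the likelihood}\label{sec:expansion}

In Sections~\ref{sec:repar} and~\ref{sec:stat}, $\theta_1$ is any regular point, and $V$ is a small enough closed ball around it.
The proofs for this section are in Appendix~\ref{app:expansion}.

\subsection{Reparametrisation of the initial state}\label{sec:repar}

Put $f_\theta(y,\omega)=\log q_\theta(y\mid\pi_\theta\omega)$.
By (H1) and (H2), the substitution $x=\pi_\theta\omega$ gives
\begin{equation}\label{eq:symbolic}
p_n(\theta)=\int\exp\Big\{\sum_{k=0}^{n-1}f_\theta(Y_k,\sigma^k\omega)\Big\}\,d\nu_\theta^\Z(\omega).
\end{equation}
The dynamics $\sigma$ no longer depends on $\theta$, and the derivatives of the $k$-th term do not grow with $k$.
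A prior with a density may give the attractor mass zero, but it has a similar representation, up to a displacement along stable manifolds.

\begin{proposition}[Reparametrisation]\label{prop:repar}
Let $\rho$ be as in case a).
There are Gibbs measures $\nu_\theta^\N$ for $\varphi_\theta$ on $\Omega_\N$, constants $c_\theta>0$, a compact metric space $\mathcal T$ with a finite measure $dt$, a continuous function $w\ge0$ on $V\times\mathcal T\times\Omega_\N$, and a continuous map $\chi$ from the support of $w$ to $M$, such that
\[
\int g(x)\rho(x)\,dx=c_\theta\iint g\big(\chi(\theta,t,\omega)\big)\,w(\theta,t,\omega)\,dt\,d\nu_\theta^\N(\omega)
\]
for all $\theta\in V$ and bounded measurable $g$, and
\begin{equation}\label{eq:track}
\dist\big(T_\theta^k\chi(\theta,t,\omega),\pi_\theta\sigma^k\omega\big)\le C\lambda^k,\quad k\ge0.
\end{equation}
\end{proposition}

\subsection{Approximation by a stationary sum}\label{sec:stat}

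Let $\mathcal Q$ be the set of mixtures of product measures $\bigotimes_{k\in\Z}q_{\vartheta_k}(\cdot\mid z_k)$ on $\mathcal Y^\Z$, with arbitrary $\vartheta_k\in\mathcal O$ and $z_k\in M$.
It contains the laws $P_\theta$, and extensions to negative times of all mixtures of the laws $P_{\theta,x}$.

\begin{proposition}\label{prop:stationary}
There is a measurable map $\ell$ with values in $C^2(V)$ such that the random functions $\ell_k=\ell(\dots,Y_{k-1},Y_k)$ have the following properties under every law in $\mathcal Q$.
\begin{enumerate}[label=(\roman*)]
\item For each $n$, every moment of $\|\ell_n\|_{C^2(V)}$ and of $\|\log p_n\|_{C^2(V)}$ is bounded, uniformly over $\mathcal Q$.
\item The sequence $\log p_n-\sum_{k=0}^{n-1}\ell_k$ converges in $C^2(V)$, almost surely and in mean square.
\item Almost surely, $\log L_n-\log p_n$ converges uniformly on $V$ to a finite continuous function.
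\end{enumerate}
\end{proposition}

\subsection{Local asymptotic normality}

We now take $\theta_1=\theta_0$, and define
\[
\Delta_n=n^{-1/2}\nabla\log p_n(\theta_0),\qquad\cI=E_{\theta_0}\big[\nabla\ell_0(\theta_0)\nabla\ell_0(\theta_0)^T\big].
\]
Neither depends on the density $\rho$.

\begin{theorem}[LAN]\label{theo:LAN}
The following statements hold.
\begin{enumerate}[label=(\roman*)]
\item The law $P$ is absolutely continuous with respect to the law of $(Y_k)_{k\ge0}$ under $P_{\theta_0}$.
\item Under $P$, the sequence $\Delta_n$ converges in distribution to $N(0,\cI)$, and, almost surely and uniformly for $s$ in bounded sets,
\[
\log\frac{L_n(\theta_0+s/\sqrt n)}{L_n(\theta_0)}=s^T\Delta_n-\frac12s^T\cI s+o(1).
\]
\item For $v\in\R^d$, we have $v^T\cI v=0$ if, and only if, $\partial_vE_\theta g=0$ at $\theta_0$ for every bounded measurable function $g$ of finitely many observations.
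\end{enumerate}
\end{theorem}

By (iii), $\cI$ is non-singular as soon as some finite block of observations has non-singular Fisher information; cf.~\cite{Douc} for the corresponding fact in hidden Markov models.
By (ii), the convolution and local asymptotic minimax theorems~\cite[Chapter~II]{IH} apply to the model with likelihood $L_n$.
If $\cI$ is non-singular, the optimal limit law is therefore $N(0,\cI^{-1})$, and we call an estimator $\theta_n^*$ \emph{efficient} if
\begin{equation}\label{eq:efficient}
\sqrt n(\theta_n^*-\theta_0)=\cI^{-1}\Delta_n+o_P(1).
\end{equation}

\section{Asymptotic distribution of the posterior}\label{sec:posterior}

We call $\theta_0$ \emph{identifiable} if every $\theta_1\in\Theta\setminus\{\theta_0\}$ satisfies at least one of the following conditions.
\begin{enumerate}[label=(I\arabic*)]
\item The point $\theta_1$ is regular and $P_{\theta_1}\neq P_{\theta_0}$.
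\item No $T_{\theta_1}$-invariant probability measure $m$ satisfies $\int P_{\theta_1,x}\,dm(x)=P_{\theta_0}$.
\end{enumerate}
Condition (I1) is the usual one.
Condition (I2) asks for no hyperbolicity and puts no restriction on $m_\theta$.
The proofs for this section are in Appendix~\ref{app:posterior}.

\begin{proposition}[Localisation]\label{prop:local}
Let $\theta_0$ be identifiable.
For every $\delta>0$ there is a $c>0$ such that, $P$-almost surely, for all large $n$,
\[
\int_{|\theta-\theta_0|\ge\delta}L_n(\theta)\,d\Pi(\theta)\le e^{-cn}p_n(\theta_0).
\]
If every point of $\Theta$ is regular, the same bound holds for the supremum of $L_n$ over $\{\theta\in\Theta:|\theta-\theta_0|\ge\delta\}$.
\end{proposition}

\begin{theorem}[Bernstein-von Mises]\label{theo:BvM}
Let $\theta_0$ be identifiable and $\cI$ non-singular.
Then, $P$-almost surely, \eqref{eq:BvM} holds, with the supremum over all Borel sets, and $n$ times the posterior covariance matrix converges to $\cI^{-1}$.
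The posterior mean $\bar\theta_n$ is efficient.
For $v\neq0$ and $a\in(0,1)$, the equal-tailed credible interval for $v^T\theta$ of level $1-a$ contains $v^T\theta_0$ with $P$-probability tending to $1-a$.
\end{theorem}

\begin{theorem}[Maximum likelihood]\label{theo:MLE}
Assume in addition that every point of $\Theta$ is regular, and let $\hat\theta_n$ be a measurable maximiser of $L_n$ over $\Theta$.
Then $\sqrt n(\hat\theta_n-\bar\theta_n)\to0$, $P$-almost surely.
In particular, $\hat\theta_n$ is efficient, and $\sqrt n(\hat\theta_n-\theta_0)$ converges in distribution to $N(0,\cI^{-1})$.
\end{theorem}

\section{Examples}\label{sec:examples}

Let $Y_k=s(x_k)+\xi_k$, for a known smooth function $s:M\to\R^e$.
The errors $\xi_k$ are independent with a known density, such that~\eqref{eq:moments} holds and the characteristic function is non-zero almost everywhere.
Suppose that, for all $\theta$ and $x$, the signal $s_k=s(T_\theta^kx)$ obeys an equation of motion
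\begin{equation}\label{eq:recursion}
s_l=\Psi_\theta(s_0,\dots,s_{l-1}),
\end{equation}
with $\Psi$ smooth on $\mathcal O\times\R^{el}$.
This holds with $l=1$ if $s$ is an embedding, that is, if the whole state is observed.
It also holds if the delay maps $x\mapsto(s_0,\dots,s_{l-1})$ are embeddings, as in Takens' theorem~\cite{Takens}.
Let $\mathcal S$ be the image of $\Lambda_{\theta_0}$ under the delay map of $T_{\theta_0}$.

\begin{proposition}\label{prop:additive}
If, for every $\theta\in\Theta\setminus\{\theta_0\}$, the functions $\Psi_\theta$ and $\Psi_{\theta_0}$ differ somewhere on $\mathcal S$, then $\theta_0$ is identifiable.
If, for every $v\neq0$, the derivative $\partial_v\Psi_{\theta_0}$ is non-zero somewhere on $\mathcal S$, then $\cI$ is non-singular.
\end{proposition}

The proof is in Appendix~\ref{app:examples}.
For a concrete case, let $M=\R^2/\Z^2$, let $\theta=(\alpha,\beta)\in\Theta=[-3,3]\times[-1/2,1/2]$, and let $T_\theta(u,z)=(u+z',z')$, where
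\[
z'=z+u+\frac{\alpha\sin2\pi u+\beta\sin2\pi z}{2\pi}.
\]
For $\theta=0$ this is Arnold's cat map.
If $|\alpha|<1$ and $\beta=0$, then $DT_\theta$ has positive entries and determinant one, so $T_\theta$ is Anosov by the cone criterion.
The Anosov parameters form an open set $\mathcal A$, and Anosov maps of the torus are mixing~\cite{KH}.
The set $\Theta$ also contains other maps: at $\theta=(-2,0)$ the origin is an elliptic fixed point.

Suppose that only $s(u,z)=e^{2\pi\mathrm iu}\in\mathbb C=\R^2$ is observed, in Gaussian noise with any known non-singular covariance.
Then~\eqref{eq:recursion} holds with $l=2$ and
\[
\Psi_\theta(s_0,s_1)=s_1^3\,\overline{s_0}\,\exp\big\{\mathrm i\alpha\operatorname{Im}s_1+\mathrm i\beta\operatorname{Im}(s_1\overline{s_0})\big\}.
\]
For $\theta_0\in\mathcal A$, the set $\mathcal S$ is the product of two unit circles.
On this connected set $\operatorname{Im}s_1$ and $\operatorname{Im}(s_1\overline{s_0})$ are linearly independent and have a common zero, so both conditions of Proposition~\ref{prop:additive} hold.
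With uniform priors on $\Theta$ and $M$, Theorem~\ref{theo:BvM} therefore applies at every interior point $\theta_0$ of $\Theta$ that belongs to $\mathcal A$, and the set $\mathcal A$ need not be known.
Theorem~\ref{theo:MLE} applies if $\Theta$ is replaced by a compact neighbourhood of $\theta_0$ in $\mathcal A\cap\Theta$.

\section{Discussion}\label{sec:discussion}

In case b), and with identifiability in the form (I1), the proofs use the model only through~\eqref{eq:symbolic}, (H2), and the bounds on $\varphi_\theta$ and $f_\theta$ stated before Lemma~\ref{lem:R}.
They therefore apply to hidden Gibbs processes on a mixing subshift, of the kind studied in~\cite{MMNP,MMN}, whenever these bounds hold.

Statement~\eqref{eq:BvM} holds for almost every fixed initial state.
The limit law of the estimators and the coverage of credible intervals, on the other hand, refer to an initial state drawn from $m^*$.
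This law may have an arbitrarily concentrated density, but we make no claim about coverage when it is a point mass.
The positivity of $q_\theta$ excludes bounded noise.

Some condition on the true dynamics is needed for the rate $n^{-1/2}$: the angle of a rotation of the circle is a frequency, for which the natural rate is $n^{-3/2}$; cf.~\cite{Serra}.
The logistic and H\'enon families at non-hyperbolic chaotic parameters are not structurally stable, so the reparametrisation is not available, and we do not know the rate of likelihood methods there.

\appendix

\section{Proofs for Section~\ref{sec:expansion}}\label{app:expansion}

\paragraph{Proof of Proposition~\ref{prop:repar}:}
\emph{The measures $\nu_\theta^\N$.}
Let $\mathrm{vol}_\theta$ be the volume on the unstable manifold that contains $\pi_\theta(\Omega_\N)$.
By (H3), $\tilde\nu_\theta(E)=\mathrm{vol}_\theta(\pi_\theta E)$ is a finite non-zero measure on $\Omega_\N$, whose image under $\pi_\theta$ is the restriction of $\mathrm{vol}_\theta$ to $\pi_\theta(\Omega_\N)$.
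Take two non-empty cylinders in $\Omega_\N$, given by words on $[1,N]$ with the same last symbol, and let $\omega\mapsto\omega'$ replace the first word by the second.
The map $\pi_\theta\sigma^N$ sends the cylinders onto two unstable fibres of one rectangle, and sends $\omega$ and $\omega'$ to the same local stable manifold.
Thus $\pi_\theta\omega\mapsto\pi_\theta\omega'$ is the restriction of a holonomy.
By (H4), the Jacobian of $\omega\mapsto\omega'$ for $\tilde\nu_\theta$ is $\exp\sum_{k\ge0}\{\varphi_\theta(\sigma^k\omega')-\varphi_\theta(\sigma^k\omega)\}$.
The function
\[
\kappa_\theta(\omega)=\exp\sum_{k<0}\big\{\varphi_\theta(\sigma^k\omega)-\varphi_\theta(\sigma^k\eta)\big\}
\]
is positive and continuous on $V\times\Omega_\N$.
Let $d\nu_\theta^\N=\kappa_\theta\,d\tilde\nu_\theta/c_\theta$, with $c_\theta$ the normalising constant.
For this measure the sum in the Jacobian runs over all $k\in\Z$.
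This is the Gibbs property for the intervals $[1,N-1]$, and it is inherited by their subintervals.

\emph{Local representation.}
Let $x_*$ be in the support of $\rho$.
By (H3) and the local product structure of $\Lambda$, the stable manifold of $x_*$ for $T_{\theta_1}$ meets the interior of $\pi(\Omega_\N)$ in a point $z_*$.
Choose $N$ such that $T_{\theta_1}^Nx_*$ is in the interior of the local stable manifold of $T_{\theta_1}^Nz_*$.
Foliate a small neighbourhood of $x_*$ smoothly by discs $D_t$, for $t$ near $0$ in $\R^{\dim E^s}$, with $D_0$ transversal at $x_*$ to the stable manifold.
Let $(\theta,t)$ be near $(\theta_1,0)$, and let $z$ be in a small open neighbourhood $O\subset\pi(\Omega_\N)$ of $z_*$ in its unstable manifold.
By transversality and the continuity in (H3), the preimage under $T_\theta^N$ of the local stable manifold of $T_\theta^Nh_\theta z$ meets $D_t$ in exactly one point $\chi(\theta,t,z)$.
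The intersection is uniformly transversal, and $\chi$ is continuous.
By (H3) again,
\[
\dist\big(T_\theta^k\chi(\theta,t,z),T_\theta^kh_\theta z\big)\le C\lambda^k,\quad k\ge0.
\]
The map $(\theta,t,z)\mapsto(\theta,\chi(\theta,t,z))$ is injective, since the discs are disjoint, and so are the local stable manifolds for different $z\in O$.
By invariance of domain it is a homeomorphism onto an open set.
After shrinking $V$, this set contains $V\times B$ for an open neighbourhood $B$ of $x_*$.

Let $\rho_B\ge0$ be continuous with compact support in $B$.
On $B$ we have $dx=j(x)\,d\mathrm{vol}_{D_t}\,dt$ for a smooth positive function $j$.
For fixed $(\theta,t)$, the map $h_\theta z\mapsto\chi(\theta,t,z)$ is a holonomy, and its Jacobian $\mathcal J(\theta,t,z)$ is continuous, as a uniform limit of continuous functions.
Changing variables in each disc gives the formula of the proposition for $\rho_B$, with $\chi(\theta,t,\omega)=\chi(\theta,t,\pi\omega)$ and
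\[
w(\theta,t,\omega)=(\rho_Bj)\big(\chi(\theta,t,\pi\omega)\big)\,\mathcal J(\theta,t,\pi\omega)/\kappa_\theta(\omega).
\]
The preimage of $V\times\operatorname{supp}\rho_B$ under the homeomorphism is compact, so $w$ remains continuous when extended by zero.
Finally, cover the support of $\rho$ by finitely many sets $B$, split $\rho$ by a partition of unity, and let $\mathcal T$ be the disjoint union of the corresponding closed balls of values of $t$.
\qed

\medskip

For the proof of Proposition~\ref{prop:stationary}, fix $y\in\mathcal Y^\Z$ and put $b_k=C_0\{1+G(y_k)\}$.
By (H1) and the chain rule, we can choose $C_0\ge1$ such that
\[
\|\partial\varphi_\theta\|_\lambda+\|\partial f_\theta(y_k,\cdot)\|_\lambda\le b_k,\quad\theta\in V,
\]
for every partial derivative $\partial$ in $\theta$ of order $0$ to $3$.
By~\eqref{eq:moments}, every moment of $b_k$ is bounded uniformly in $k$ and over $\mathcal Q$.
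The same then holds for
\[
B_k=\sum_{j\in\Z}b_j\lambda^{|j-k|/2}.
\]
Let $B_*$ be one plus the supremum of the expectations of $B_k$, and call the site $k$ \emph{good} if $B_k\le B_*$.
Let $R_*$ be a large constant, depending only on $r$.
Define $R_n\le\infty$ as the smallest integer $R\ge R_*$ such that, for every integer $D\ge R$,
\begin{enumerate}[label=(R\arabic*)]
\item $B_k\le D^{1/4}$ for $|k-n|\le D$;
\item any $\lfloor\sqrt D\rfloor$ consecutive sites in $[n-D,n+D]$ include a good one.
\end{enumerate}

\begin{lemma}\label{lem:R}
Every moment of $R_n$ is bounded, uniformly in $n$ and over $\mathcal Q$.
\end{lemma}
\begin{proof}
It suffices to consider product measures.
Let $s\ge2$.
By Markov's inequality, (R1) fails for a given $D$ with probability at most $C_sD^{1-s/4}$.
The average of $B_k$ over $m$ consecutive sites is $\sum_ja_jb_j$, with $0\le a_j\le C/m$ and $\sum_ja_j\le C$.
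By the Marcinkiewicz-Zygmund inequality, its deviation from its mean has $L^s$ norm at most $C_s(\sum_ja_j^2)^{1/2}\le C_sm^{-1/2}$.
If none of the sites is good, this deviation exceeds one.
So (R2) also fails with probability at most $C_sD^{1-s/4}$.
Summing over $D\ge R$ bounds the probability of $R_n>R$ by $C_sR^{2-s/4}$ for $s>8$ and $R\ge R_*$, and $s$ is arbitrary.
\end{proof}

For a set $A\subset\Z$ of observation times, put
\[
F_k(\omega)=\varphi_\theta(\sigma^k\omega)+1_A(k)f_\theta(y_k,\sigma^k\omega),\qquad
H(\omega',\omega)=\sum_{k\in\Z}\{F_k(\omega')-F_k(\omega)\}.
\]
Define $\gamma_I^{A,\omega}$ as in~\eqref{eq:spec}, with weights proportional to $\exp H(\omega',\omega)$.
If $\omega$ and $\omega'$ agree outside a set $E$, then $|F_k(\omega')-F_k(\omega)|\le b_k\lambda^{\dist(k,E)}$, and likewise for the derivatives.
Hence, for finite $E$ and derivatives $\partial$ of order at most 3,
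\begin{equation}\label{eq:energy}
|\partial H(\omega',\omega)|\le\sum_{k\in E}B_k.
\end{equation}

\begin{lemma}[Forgetting]\label{lem:forget}
Let $n\ge0$, $D\ge R_n$, $J\in\{\Z,\N\}$ and $I=J\cap[n-D,n+D]$.
Let $\omega,\omega'\in\Omega_J$, and let $A$ and $A'$ have the same intersection with $[n-2D,n+2D]$.
Then, for every $\theta\in V$, the laws of the coordinates in $[n-D/2,n+D/2]$ under $\gamma_I^{A,\omega}$ and $\gamma_I^{A',\omega'}$ are at total variation distance at most $Ce^{-c\sqrt D}$.
\end{lemma}
\begin{proof}
Replacing $A$ by $A'$ changes the logarithm of each unnormalised weight by at most
\[
\sum_{|k-n|>2D}b_k\lambda^{|k-n|-D}\le\lambda^{D/2}(B_{n-D}+B_{n+D})\le2\lambda^{D/2}D^{1/4},
\]
so we may take $A=A'$.
Since $I$ has more than $r$ sites, we can change the boundary condition on one side at a time.
We treat the left side.
If $J=\N$ and $n-D\le1$, there is nothing to change, so we may assume that $I=[n-D,n+D]$.
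The right side is treated by reversing time; all that is needed of the opposite end of $I$ is that it lies at least $r$ sites beyond the site $l$ defined below, and this holds in both cases.

Consider four sequences $\omega^{ab}$, $a,b\in\{1,2\}$.
Suppose that $\omega^{1b}$ and $\omega^{2b}$ agree on $[i,\infty)$, and that $\omega^{a1}$ and $\omega^{a2}$ differ only at finitely many sites, all in $[k,\infty)$.
Grouping the four values of $F_j$ in the two possible ways gives
\begin{equation}\label{eq:four}
\big|H(\omega^{11},\omega^{12})-H(\omega^{21},\omega^{22})\big|\le2\sum_jb_j\lambda^{\max\{j-i,\,k-j,\,0\}}.
\end{equation}
We also use that, if two probability vectors satisfy $Q_1(\tau)Q_2(\tau')\le\Gamma Q_1(\tau')Q_2(\tau)$ for all $\tau,\tau'$, then $Q_1\le\Gamma Q_2$, so that their total variation distance is at most $1-1/\Gamma$.

Fix the right boundary condition, and put $l=n-\lfloor D/2\rfloor$ and $m=\lfloor\sqrt D\rfloor$.
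For $n-D\le k\le l$ and an allowed past $\xi=(\xi_j)_{j<k}$, let $\gamma_k^\xi$ be the measure on the interval $[k,n+D]$ with left boundary condition $\xi$.
We compare two pasts $\xi$ and $\xi'$ in two ways.

First, suppose that they agree on $[k-m,k-1]$, so that they admit the same continuations.
With $i=k-m$, the exponent in~\eqref{eq:four} is at least $m/2$ and at least $|j-k|$, hence at least $m/4+|j-k|/2$.
The laws of the coordinates in $[k,\infty)$ under $\gamma_k^\xi$ and $\gamma_k^{\xi'}$ are therefore at distance at most $2\lambda^{m/4}B_k$.

Second, let the pasts be arbitrary.
Every allowed sequence on $[k+r,\infty)$ with the given right boundary condition can be joined to either past by at least one and at most $K^r$ words.
With $i=k+r$, the exponent in~\eqref{eq:four} is at least $|j-k|-r$, whichever words are used.
So the laws of the coordinates in $[k+r,\infty)$ satisfy the inequality above with $\Gamma=K^{2r}\exp(2\lambda^{-r}B_k)$.
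If $k$ is good, they are at distance at most $1-c_0$, where $c_0=K^{-2r}\exp(-2\lambda^{-r}B_*)$.

Let $\delta_k$ be the supremum over $\xi,\xi'$ of the distance between the laws of the coordinates in $[l,\infty)$ under $\gamma_k^\xi$ and $\gamma_k^{\xi'}$.
For $k<k'\le l$, conditioning $\gamma_k^\xi$ on the coordinates in $[k,k'-1]$ gives a measure of the form $\gamma_{k'}^{\zeta}$, so $\delta_k\le\delta_{k'}$.
Let $k$ be good and $k'=k+r+m\le l$.
By the second comparison, we can couple the coordinates in $[k,k'-1]$ so that the last $m$ of them agree with probability at least $c_0$.
The first comparison, at $k'$, and (R1) then give
\[
\delta_k\le(1-c_0)\delta_{k'}+2\lambda^{m/4}D^{1/4}.
\]
Start at $n-D$, move to the next good site, apply this inequality, and repeat.
By (R2), each step advances at most $2m+r$ sites, so at least $c\sqrt D$ steps fit before $l$.
Hence $\delta_{n-D}\le(1-c_0)^{c\sqrt D}+2\lambda^{m/4}D^{1/4}/c_0\le Ce^{-c\sqrt D}$.
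\end{proof}

\paragraph{Proof of Proposition~\ref{prop:stationary}:}
By Lemma~\ref{lem:R}, all $R_n$ are finite almost surely.

\emph{Finite-volume approximations.}
For $n\ge0$ and $I_D=J\cap[n-D,n+D]$, let
\[
\ell_{n,D}^{A,J}(\theta)=\log\int\exp\{f_\theta(y_n,\sigma^n\omega)\}\,d\gamma_{I_D}^{A,\eta}(\omega).
\]
Let $D\ge R_n$.
This function is bounded by $b_n\le D^{1/4}$, and it is the difference of the logarithms of two finite sums of exponentials.
Its derivatives of order at most 3 are therefore polynomials in averages of products of derivatives of the exponents, with at most three such derivatives in each term.
By~\eqref{eq:energy} and (R1), these derivatives are at most $CD^2$.
Thus
\begin{equation}\label{eq:crude}
\|\ell_{n,D}^{A,J}\|_{C^3(V)}\le CD^6.
\end{equation}
The integrand lies between $e^{-b_n}$ and $e^{b_n}$.
It changes by at most $e^{b_n}b_n\lambda^{D/2}$ when coordinates outside $[n-D/2,n+D/2]$ are changed.
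Since $b_n\le D^{1/4}$, Lemma~\ref{lem:forget} shows that the following changes alter $\ell_{n,D}^{A,J}$ by at most $Ce^{-c\sqrt D}$, uniformly on $V$: replacing $\eta$ by another element of $\Omega_J$, and modifying $A$ outside $[n-2D,n+2D]$.
The same is true of replacing $D$ by $D+1$, because $\gamma_{I_{D+1}}^{A,\eta}$ is a mixture of measures $\gamma_{I_D}^{A,\omega}$ with $\omega\in\Omega_J$.
By~\eqref{eq:interp} and~\eqref{eq:crude}, all three bounds also hold in $C^2(V)$, with other constants.
Consequently $\ell_{n,D}^{A,J}$ has a limit $\ell_n^{A,J}$ in $C^2(V)$ as $D\to\infty$, and
\begin{equation}\label{eq:limit}
\|\ell_n^{A,J}-\ell_{n,D}^{A,J}\|_{C^2(V)}\le Ce^{-c\sqrt D}\quad(D\ge R_n),\qquad\|\ell_n^{A,J}\|_{C^2(V)}\le CR_n^6.
\end{equation}

Let $\ell_n$ be the limit for $A=(-\infty,n-1]$ and $J=\Z$.
It does not depend on $\eta$, so it is almost surely a fixed measurable function of $(\dots,y_{n-1},y_n)$.
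Let $\ell_n^J$ be the limit for $A=[0,n-1]$.
For $D=\lfloor n/2\rfloor\ge R_n$, the two sets $A$ agree on $[n-2D,n+2D]$, and $I_D=[n-D,n+D]$ for both choices of $J$.
Hence
\[
\|\ell_n^J-\ell_n\|_{C^2(V)}\le Ce^{-c\sqrt n}+CR_n^6\,1\{R_n>\lfloor n/2\rfloor\}.
\]
By Lemma~\ref{lem:R}, the $L^2$ norms of the right side are summable.
So the series $\sum_n(\ell_n^J-\ell_n)$ converges in $C^2(V)$, almost surely and in mean square.

\emph{Assertions (i) and (ii).}
Define $p_n^J$ by~\eqref{eq:symbolic} with $\nu_\theta^J$ in place of $\nu_\theta^\Z$.
Let $\nu_{n,\theta}^J$ be the probability measure whose density with respect to $\nu_\theta^J$ is proportional to the integrand there.
Its conditional law given the coordinates outside a finite interval $I\subset J$ is $\gamma_I^{[0,n-1],\omega}$.
Therefore
\[
\frac{p_{n+1}^J(\theta)}{p_n^J(\theta)}=\int\exp\{f_\theta(y_n,\sigma^n\omega)\}\,d\nu_{n,\theta}^J(\omega)
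\]
is an average of the values of $\exp\ell_{n,D}^{[0,n-1],J}(\theta)$ over boundary conditions in $\Omega_J$.
Letting $D\to\infty$, we find that it equals $\exp\ell_n^J(\theta)$.
Thus $\log p_n^J=\sum_{k<n}\ell_k^J$.
For $J=\Z$ this gives (ii), and (i) follows from~\eqref{eq:limit} and Lemma~\ref{lem:R}.
It also shows that $\log p_n^\N-\log p_n$ converges in $C^2(V)$.

\emph{Assertion (iii).}
Only case a) needs proof.
By Proposition~\ref{prop:repar},
\[
L_n(\theta)=c_\theta\,p_n^\N(\theta)\int W_n(\theta,\omega)\,d\nu_{n,\theta}^\N(\omega),
\]
where
\[
W_n(\theta,\omega)=\int w(\theta,t,\omega)\prod_{k=0}^{n-1}\frac{q_\theta(y_k\mid T_\theta^k\chi(\theta,t,\omega))}{q_\theta(y_k\mid\pi_\theta\sigma^k\omega)}\,dt.
\]
By~\eqref{eq:track}, the logarithm of the $k$-th factor is at most $Cb_k\lambda^k$ in absolute value, and these bounds are summable.
So $W_n$ converges uniformly on $V\times\Omega_\N$ to a continuous function $W\ge0$.
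For no $\theta$ does $W(\theta,\cdot)$ vanish identically, since $w(\theta,\cdot,\cdot)$ does not.

Let $E\subset\Omega_\N$ be a non-empty cylinder, determined by the coordinates in $[1,N]$.
Lemma~\ref{lem:forget}, centred at 0, gives
\[
\sup_{\theta\in V}\big|\nu_{n,\theta}^\N(E)-\gamma_{[1,D]}^{[0,\infty),\eta}(E)\big|\le Ce^{-c\sqrt D},\qquad D\ge\max\{R_0,2N\},\quad n>2D.
\]
The second term is continuous in $\theta$ and free of $n$.
So $\nu_{n,\theta}^\N(E)$ converges uniformly on $V$ to a continuous function.
Conditioning on the coordinates outside $[1,N+r]$ and using~\eqref{eq:energy} gives
\[
\nu_{n,\theta}^\N(E)\ge K^{-N-r}\exp\Big(-\sum_{k=1}^{N+r}B_k\Big),
\]
so the limit is positive.
Now $W$ is a uniform limit of finite sums $\sum_ia_i(\theta)1_{E_i}(\omega)$, with continuous $a_i$ and cylinders $E_i$, and each $W(\theta,\cdot)$ is bounded away from zero on some cylinder.
Hence $\int W_n\,d\nu_{n,\theta}^\N$ converges uniformly on $V$ to a continuous positive function.
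The same argument with $A=\emptyset$ shows that $1/c_\theta=\int W_0\,d\nu_\theta^\N$ is continuous and positive.
This proves (iii).
\qed

\paragraph{Proof of Theorem~\ref{theo:LAN}:}
For (i), let $\rho$ be any continuous density with compact support in the basin, and let $P_\rho=\int P_{\theta_0,x}\rho(x)\,dx$.
By Proposition~\ref{prop:stationary}(iii) for this density, the likelihood ratio of $P_\rho$ to $P_{\theta_0}$ for $Y^{(n)}$ has a finite limit $P_\rho$-almost surely.
By the Lebesgue decomposition along a filtration~\cite[Section~VII.6]{Shiryaev}, $P_\rho\ll P_{\theta_0}$.
As $\rho$ is arbitrary, a $P_{\theta_0}$-null set is $P_{\theta_0,x}$-null for Lebesgue almost every $x$ in the basin.
It is also $P_{\theta_0,x}$-null for $\mu_{\theta_0}$-almost every $x$, and (i) follows.

For (ii), we first work under $P_{\theta_0}$.
The process $(Y_k)$ is mixing, and hence ergodic, because $\mu_{\theta_0}$ is mixing and disjoint blocks of observations are independent given the orbit.
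Write $S_n=\log p_n$, and fix $n$.
The functions $\nabla p_n=p_n\nabla S_n$ and $\nabla^2p_n=p_n(\nabla^2S_n+\nabla S_n\nabla S_n^T)$ are continuous in $\theta$ for almost every value of the data.
They are bounded by $Zp_n(\theta)$, where $Z=C(1+\|S_n\|_{C^2(V)})^2$ satisfies $\sup_{\theta\in V}E_\theta Z^2<\infty$.
By Scheff\'e's lemma and a truncation of $Z$, they are continuous in $L^1$.
So $\theta\mapsto p_n(\theta)$ is twice continuously differentiable in $L^1$.
For bounded $g=g(Y^{(n)})$ this gives, at $\theta_0$,
\begin{equation}\label{eq:bartlett}
\nabla E_\theta g=E_{\theta_0}[g\nabla S_n],\qquad E_{\theta_0}[\nabla S_n\nabla S_n^T]=-E_{\theta_0}\nabla^2S_n.
\end{equation}
By the first identity, $\nabla S_{n+1}-\nabla S_n$ is orthogonal to all bounded functions of $Y^{(n)}$.
By Proposition~\ref{prop:stationary}(ii), its $L^2$ distance to $\nabla\ell_n(\theta_0)$ tends to zero.
By stationarity, $\nabla\ell_0(\theta_0)$ is then orthogonal to all bounded functions of $(Y_{-m},\dots,Y_{-1})$, for every $m$.
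Thus $(\nabla\ell_k(\theta_0))$ is a stationary, ergodic, square integrable martingale difference sequence.
Dividing the second identity in~\eqref{eq:bartlett} by $n$ and using Proposition~\ref{prop:stationary}(ii) gives $\cI=-E_{\theta_0}\nabla^2\ell_0(\theta_0)$.
By the ergodic theorem, almost surely,
\begin{equation}\label{eq:lln}
\frac1n\nabla S_n(\theta_0)\to0,\qquad\lim_{\delta\to0}\limsup_{n\to\infty}\sup_{|\theta-\theta_0|\le\delta}\Big|\frac1n\nabla^2S_n(\theta)+\cI\Big|=0.
\end{equation}
Indeed, the upper limit is at most $E_{\theta_0}\sup_{|\theta-\theta_0|\le\delta}|\nabla^2\ell_0(\theta)-\nabla^2\ell_0(\theta_0)|$, which tends to zero with $\delta$ by dominated convergence.
Taylor's formula and Proposition~\ref{prop:stationary}(iii) give the expansion in (ii).
By (i), the expansion and~\eqref{eq:lln} hold $P$-almost surely as well.

By the central limit theorem for stationary ergodic martingale differences~\cite{Billingsley}, $n^{-1/2}\sum_{k<n}\nabla\ell_k(\theta_0)$ converges in distribution to $N(0,\cI)$ under $P_{\theta_0}$.
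By Eagleson's theorem~\cite{Eagleson}, such a limit for the normalised sums of a stationary ergodic sequence persists under every absolutely continuous change of measure.
We apply this with the density of $P$ given by (i).
Since $\Delta_n$ differs from the normalised sum by $o(1)$ almost surely, (ii) follows.

For (iii), let $v^T\cI v=0$.
Then $\partial_v\ell_k(\theta_0)=0$ almost surely, so $\partial_vS_n(\theta_0)$ is bounded in $L^2$.
Let $g$ be a bounded function of $l$ consecutive observations, and put $Z_n=\sum_{k=0}^{n-l}\{g(Y_k,\dots,Y_{k+l-1})-E_{\theta_0}g\}$.
Every $P_\theta$ is stationary, so~\eqref{eq:bartlett} gives
\[
(n-l+1)|\partial_vE_\theta g|=\big|E_{\theta_0}[Z_n\,\partial_vS_n]\big|\le C\big(E_{\theta_0}Z_n^2\big)^{1/2}.
\]
The right side is $o(n)$ by the mean ergodic theorem, and therefore $\partial_vE_\theta g=0$.
Conversely, if all these derivatives vanish, then $\partial_vS_n(\theta_0)=0$ almost surely by~\eqref{eq:bartlett}, and $v^T\cI v=\lim_nn^{-1}E_{\theta_0}(\partial_vS_n)^2=0$.
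\qed

\section{Proofs for Section~\ref{sec:posterior}}\label{app:posterior}

By Theorem~\ref{theo:LAN}(i), it suffices to prove the almost sure statements under $P_{\theta_0}$.

\paragraph{Proof of Proposition~\ref{prop:local}:}
By compactness, it is enough to prove the bounds on some neighbourhood of each $\theta_1\neq\theta_0$.
We use tests of the following form.
Let $g_1,\dots,g_N$ be functions of $(Y_0,\dots,Y_{l-1})$ with $|g_i|\le1$ and $E_{\theta_0}g_i=0$, let $\epsilon>0$ and $n'=n-l+1$, and put
\[
\mathcal E_n=\Big\{\max_i\frac1{n'}\sum_{k=0}^{n'-1}g_i(Y_k,\dots,Y_{k+l-1})\le\epsilon\Big\}.
\]
By the ergodic theorem, $\mathcal E_n$ occurs for all large $n$, almost surely.
The functions $\bar g_i(\theta,x)=\int g_i\,dP_{\theta,x}$ are continuous, by Scheff\'e's lemma.
Under $P_{\theta,x}$ the observations are independent, and each affects an average by at most $2l/n'$.
The bounded differences inequality~\cite[Theorem~6.2]{BLM} thus gives a $c>0$ such that, for large $n$, $P_{\theta,x}(\mathcal E_n)\le e^{-cn}$ whenever
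\begin{equation}\label{eq:separated}
\max_i\frac1{n'}\sum_{k=0}^{n'-1}\bar g_i(\theta,T_\theta^kx)\ge2\epsilon.
\end{equation}
Moreover, let $u_n\ge0$ be functions of $Y^{(n)}$ whose integrals over $\mathcal E_n$ are exponentially small.
These integrals equal $E_{\theta_0}[1_{\mathcal E_n}u_n/p_n(\theta_0)]$.
By Markov's inequality and the Borel-Cantelli lemma, there is a $c>0$ such that
\begin{equation}\label{eq:BC}
u_n\le e^{-cn}p_n(\theta_0)\quad\text{for all large $n$, almost surely.}
\end{equation}

Suppose that (I1) holds.
Take $N=1$, and choose $g_1$ with $E_{\theta_1}g_1=3\epsilon>0$.
By (H2), the set of $x$ for which~\eqref{eq:separated} fails at $\theta_1$ has exponentially small $\mu_{\theta_1}$-measure.
So~\eqref{eq:BC} holds for $u_n=p_n(\theta_1)$.
Apply Proposition~\ref{prop:stationary} at $\theta_1$, under the law $P_{\theta_0}\in\mathcal Q$.
With the ergodic theorem it gives, almost surely and uniformly in $\theta\in V$,
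\[
\log L_n(\theta)-\log p_n(\theta_1)\le C|\theta-\theta_1|\sum_{k<n}\|\ell_k\|_{C^2(V)}+O(1)\le Cn|\theta-\theta_1|+O(1).
\]
On a small enough non-random ball around $\theta_1$, the supremum of $L_n$ therefore satisfies~\eqref{eq:BC}, with a smaller $c$.
At a regular point (I2) implies (I1), so this also proves the last assertion of the proposition.

Suppose that (I2) holds.
For each $T_{\theta_1}$-invariant $m$ there is a function $g$ as above with $\int\bar g(\theta_1,x)\,dm(x)>0$.
The invariant measures form a weakly compact set, so there are $g_1,\dots,g_N$ and $\epsilon>0$ such that $\max_i\int\bar g_i(\theta_1,x)\,dm(x)\ge3\epsilon$ for all of them.
Then~\eqref{eq:separated} holds for all $x$, all $\theta$ in a neighbourhood $V_1$ of $\theta_1$, and all large $n$.
Otherwise, it would fail along orbit segments with lengths tending to infinity and parameters tending to $\theta_1$.
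A weak limit point of their empirical measures would be $T_{\theta_1}$-invariant, and would contradict the choice of the $g_i$.
Hence~\eqref{eq:BC} holds for $u_n=\int_{V_1}L_n\,d\Pi$.
\qed

\paragraph{Proof of Theorem~\ref{theo:BvM}:}
We fix a realisation for which~\eqref{eq:lln} holds, Proposition~\ref{prop:local} holds for all rational $\delta$, and $e_n=\log L_n-S_n$ converges uniformly on $V$ to a continuous function $e_\infty$.
Choose a rational $\delta$ such that the ball $V_0=\{|\theta-\theta_0|\le\delta\}$ lies in $V\cap\Theta$, the density $\varpi$ is bounded on $V_0$, and $-\nabla^2S_n\ge n\cI/2$ on $V_0$ for large $n$.
Then $S_n$ has a unique maximiser $\tilde\theta_n$ on $V_0$.
Since $\nabla S_n(\theta_0)=o(n)$, we have $\tilde\theta_n\to\theta_0$, so that $\nabla S_n(\tilde\theta_n)=0$ for large $n$.
By Taylor's formula and~\eqref{eq:lln},
\begin{equation}\label{eq:concave}
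S_n(\theta)-S_n(\tilde\theta_n)\le-\frac n4(\theta-\tilde\theta_n)^T\cI(\theta-\tilde\theta_n),\quad\theta\in V_0,
\end{equation}
and $\sqrt n(\tilde\theta_n-\theta_0)=\{\cI+o(1)\}^{-1}\Delta_n$.
Thus $\tilde\theta_n$ satisfies~\eqref{eq:efficient}.

The posterior density of $s=\sqrt n(\theta-\tilde\theta_n)$ is proportional to
\[
\psi_n(s)=\frac{\varpi(\theta)L_n(\theta)}{p_n(\tilde\theta_n)},\qquad\theta=\tilde\theta_n+s/\sqrt n.
\]
By~\eqref{eq:lln}, for each $s$ this converges to
\[
\psi(s)=\varpi(\theta_0)\exp\big\{e_\infty(\theta_0)-s^T\cI s/2\big\}.
\]
Where $\theta\in V_0$, it is bounded by a multiple of $\exp(-s^T\cI s/4)$, uniformly in large $n$, by~\eqref{eq:concave}.
Since $\Theta$ is bounded and $p_n(\tilde\theta_n)\ge p_n(\theta_0)$, Proposition~\ref{prop:local} bounds the integral of $(1+|s|^2)\psi_n(s)$ over the remaining values of $s$ by $Cn^{1+d/2}e^{-cn}$.
By dominated convergence,
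\[
\int(1+|s|^2)\,|\psi_n(s)-\psi(s)|\,ds\to0.
\]
So the posterior law of $s$ converges to $N(0,\cI^{-1})$ in total variation, together with its first two moments.
In particular $\sqrt n(\bar\theta_n-\tilde\theta_n)\to0$.
This gives~\eqref{eq:BvM}, the limit of the covariance matrix and the efficiency of $\bar\theta_n$.

By~\eqref{eq:BvM}, the credible interval has endpoints
\[
v^T\bar\theta_n\pm n^{-1/2}\big\{z_{1-a/2}(v^T\cI^{-1}v)^{1/2}+o(1)\big\},
\]
where $z_{1-a/2}$ is the standard normal quantile.
Its coverage tends to $1-a$, since $\sqrt n\,v^T(\bar\theta_n-\theta_0)$ converges in distribution to $N(0,v^T\cI^{-1}v)$ under $P$.
\qed

\paragraph{Proof of Theorem~\ref{theo:MLE}:}
The function $L_n$ is continuous near every regular point, so it attains its maximum on $\Theta$.
We keep the notation of the previous proof.
Since $L_n(\theta_0)/p_n(\theta_0)$ has a positive limit, the last assertion of Proposition~\ref{prop:local} gives $\hat\theta_n\to\theta_0$ almost surely.
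From $L_n(\hat\theta_n)\ge L_n(\tilde\theta_n)$ and~\eqref{eq:concave},
\[
\frac n4(\hat\theta_n-\tilde\theta_n)^T\cI(\hat\theta_n-\tilde\theta_n)\le e_n(\hat\theta_n)-e_n(\tilde\theta_n)\to0.
\]
The theorem follows, because $\sqrt n(\bar\theta_n-\tilde\theta_n)\to0$.
\qed

\section{Proofs for Section~\ref{sec:examples}}\label{app:examples}

\paragraph{Proof of Proposition~\ref{prop:additive}:}
Write $\mathbf s=(s_0,\dots,s_{l-1})$.
For $\theta$ near $\theta_0$, let $Q_\theta$ be the law of $(\mathbf s,s_l)$ when $x$ has law $\mu_\theta$.
By (H2), the law of $\mathbf s$ under $Q_{\theta_0}$ has support $\mathcal S$.

Suppose that (I2) fails for some $\theta_1\neq\theta_0$ and some invariant measure $m$.
Dividing by the characteristic function of the errors shows that $(\mathbf s,s_l)$ has law $Q_{\theta_0}$ under $(\theta_1,m)$.
By~\eqref{eq:recursion}, $\Psi_{\theta_1}(\mathbf s)=s_l=\Psi_{\theta_0}(\mathbf s)$ almost surely under this law.
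By continuity the two functions agree on $\mathcal S$, which proves the first assertion.

For the second, let $v^T\cI v=0$, and let $\widehat Q_\theta$ be the characteristic function of $Q_\theta$.
Theorem~\ref{theo:LAN}(iii), applied to sines and cosines of linear functions of $(Y_0,\dots,Y_l)$, gives $\partial_v\widehat Q_\theta(\zeta)=0$ at $\theta_0$ for almost every $\zeta$.
By (H1) and (H2),
\[
|\widehat Q_\theta(\zeta)-\widehat Q_{\theta_0}(\zeta)|\le C(1+|\zeta|)\,|\theta-\theta_0|.
\]
Fourier inversion and dominated convergence then give $\partial_v\int g\,dQ_\theta=0$ at $\theta_0$ for every smooth $g$ with compact support.
Choose $g$ such that, on the compact set $s(M)^{l+1}$,
\[
g(\mathbf s,s_l)=\big\{\partial_v\Psi_{\theta_0}(\mathbf s)\big\}^T\big\{s_l-\Psi_{\theta_0}(\mathbf s)\big\}.
\]
By~\eqref{eq:recursion} and the weak continuity of $Q_\theta$,
\[
\int g\,dQ_{\theta_0+tv}=t\int|\partial_v\Psi_{\theta_0}(\mathbf s)|^2\,dQ_{\theta_0}+o(t),\quad t\to0.
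\]
The integral on the right must vanish.
So $\partial_v\Psi_{\theta_0}=0$ on $\mathcal S$, and hence $v=0$.
\qed

\end{document}
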